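# THE UNITARY DUAL OF THE IWAHORI-HECKE ALGEBRA

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The Iwahori-Hecke algebra is a $*$-algebra, but its trace detects only the tempered part of its unitary dual. We give a criterion which decides unitarity for every simple module. Each simple module of the graded Hecke algebra with real central character receives a filtration, obtained from a hyperbolic restriction of the Springer sheaf. At rational central characters an invariant Hermitian form satisfies the Hodge-Riemann relations for this filtration. In all cases the module is unitary if and only if one explicit involution acts on the graded pieces by alternating signs. The criterion holds for equal parameters, for the parameters of unipotent representations, and for all real parameters in types $B$ and $C$. In the first two cases we compute the graded character from Green functions and Kazhdan-Lusztig polynomials.

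CONTENTS

1. Notations and main result
2. Hodge-Riemann relations for a hyperbolic action
3. The filtration on a simple module
4. The graded character

## 1. Notations and main result

The generating function of [22] leads to the spectral decomposition of the trace of the Iwahori-Hecke algebra [23]. Only tempered modules occur in that decomposition. Our aim is to decide which of the other simple modules are unitary.

This section recalls the standard reduction of the problem and states the result. Section 2 proves the geometric theorem on which it rests, Section 3 applies this to Hecke algebras, and Section 4 makes the answer computable.

### 1.1. The graded Hecke algebra

Let $\mathfrak a$ be a real vector space and $R\subset\mathfrak a^*$ a reduced root system spanning $\mathfrak a^*$, with a chosen basis. Let $W$ be the Weyl group, $w_0$ its longest element, and $k:R\to\mathbf R$ a $W$-invariant function. The graded Hecke algebra $\mathbb H$ is generated by $\mathbf C[W]$ and the polynomial algebra $\mathbf C[\mathfrak a]$, subject to
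$$s_\alpha\xi-s_\alpha(\xi)s_\alpha=k_\alpha\,\xi(\alpha^\vee)\qquad(\alpha\text{ simple},\ \xi\in\mathfrak a^*).\tag{1.1}$$
A simple module has finite dimension, and its central character is an orbit $W\lambda\subset\mathfrak a_{\mathbf C}$. We call it *real* if $\lambda\in\mathfrak a$, and *rational* if all $\alpha(\lambda)$ and $k_\alpha$ are rational.

### 1.2. Two star operations

Let $\bullet$ be the anti-linear anti-involution with $w^\bullet=w^{-1}$ and $\xi^\bullet=\xi$ for $\xi\in\mathfrak a^*$. Let $\delta$ be the automorphism with $\delta(w)=w_0ww_0$ and $\delta(\xi)=-w_0(\xi)$. Put
$$\vartheta(h)=w_0\,\delta(h)\,w_0,\qquad h^*=\vartheta(h^\bullet).$$
The involution $\vartheta$ fixes $W$ and commutes with $\bullet$. The operation $*$ is the graded form of the rule $\theta_x^*=T_{w_0}\theta_{-w_0(x)}T_{w_0}^{-1}$ of [22, Proposition 1.12]. A simple module is *Hermitian* if it has a nonzero $*$-invariant Hermitian form, and *unitary* if this form is definite.

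**Theorem 1.1** (Barbasch-Moy [7]). *Let $\Pi$ be an irreducible representation with Iwahori fixed vectors of a split adjoint $p$-adic group. Let $s$ be the compact part of its central character, an element of the dual group. Lusztig's reduction attaches to $\Pi$ a simple module with real central character of the graded Hecke algebra of the centralizer of $s$, with $k=1$. Then $\Pi$ is unitary if and only if this module is unitary.*

For a Hermitian module the central character vanishes in the central directions of the centralizer. So only the algebras of Subsection 1.1 need to be considered.

### 1.3. The parameters

We call $k$ *geometric* if each irreducible component of $R$ is of one of the following kinds.

(I) $k$ is constant.

(II) The type is $B_n$ or $C_n$, and $k$ is arbitrary.

(III) $w_0=-1$, and $k$ is a real multiple of the parameter function attached in [17] to a cuspidal local system.

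The other entries of Lusztig's list in [17] are of kind (I). Hence the graded algebras used in [18] to classify unipotent representations all have geometric parameters. The only cases we exclude are $G_2$ and $F_4$ with the remaining ratios of the two parameters.

### 1.4. The main result

**Theorem 1.2.** *Let $k$ be geometric, and let $L$ be a simple $\mathbb H$-module with real central character. The construction of Section 3 gives an exhaustive filtration $0=F_{-1}\subsetneq F_0\subset F_1\subset\cdots$ of $L$, with $WF_p=F_p$ and $\mathfrak a^*F_p\subset F_{p+1}$, and a nondegenerate $\bullet$-invariant Hermitian form $\langle\cdot,\cdot\rangle$. They have the following properties.*

(a) *If the central character is rational, the form is nondegenerate on each $F_p$, and*
$$(-1)^p\langle a,a\rangle>0\qquad\text{for }0\ne a\in F_p\cap F_{p-1}^\perp .$$

(b) *Let $L=L_+\oplus L_-$ be a $W$-stable orthogonal decomposition into a positive and a negative definite subspace. In the representation ring of $W$,*
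$$[L_+]-[L_-]=\sum_p(-1)^p[\operatorname{gr}_pL].$$

(c) *$L$ is Hermitian if and only if it has an involution $\vartheta_L$ with $\vartheta_Lh=\vartheta(h)\vartheta_L$ for all $h\in\mathbb H$. This involution preserves the filtration. The module $L$ is unitary if and only if, for one of the two choices of sign of $\vartheta_L$,*
$$\vartheta_L=(-1)^p\ \text{ on }\operatorname{gr}_pL\ \text{ for all }p .$$

Together with Theorem 1.1, this determines the Iwahori-spherical unitary dual of every split adjoint $p$-adic group.

The filtration is easy to describe when $k=1$. Let $\mathfrak g$ be the semisimple Lie algebra with root system $R$, let $\mathfrak g_a$ be the eigenspaces of $\operatorname{ad}\lambda$, and let $\pi:T^*\mathcal B\to\mathfrak g$ be the Springer map. The module $L$ is a quotient of the standard module of some $e\in\mathfrak g_1$. We realize the standard module as a specialization of the equivariant Borel-Moore homology of
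$$\pi^{-1}(e+\mathfrak g_{>1}),$$
and filter it by codimension. This variety contains the Springer fibre of $e$, and it changes when $\lambda$ crosses a reducibility hyperplane.

If $w_0=-1$ we may take $\vartheta_L=w_0$. This gives:

**Corollary 1.3.** *If $w_0=-1$, then $L$ is unitary if and only if*
$$\Big|\sum_p(-1)^p\operatorname{tr}(w_0,\operatorname{gr}_pL)\Big|=\dim L .$$

In cases (I) and (III), Theorem 4.1 computes both sides by a finite recursion. This includes $E_7$ and $E_8$.

**Example 1.4.** Take type $A_1$ with $k=1$, and let $\nu=\alpha(\lambda)\ge0$, $\nu\neq1$. The simple module has a basis $a$, $b=(\alpha-1)a$, with $sa=a$, $sb=-b$ and $\langle b,b\rangle=(\nu^2-1)\langle a,a\rangle$.

For $\nu<1$ the variety $\pi^{-1}(\mathfrak g_{>1})$ is $\mathbf P^1$. There are two graded pieces, and $L$ is unitary. For $\nu>1$ it is the union of $\mathbf P^1$ and one cotangent fibre. Its Borel-Moore homology lies in a single degree, and $L$ is not unitary.

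**Example 1.5.** Take type $G_2$ with $k=1$. Suppose that $\lambda$ is dominant, $\mathfrak g_1=0$, and $n=\dim\mathfrak g_{>1}\le 2$. All nonzero elements of $\mathfrak g_{>1}$ then lie in the minimal orbit. Put $B_e(u)=\sum u^i[H_{2i}(\mathcal B_e)]$. By additivity, the Borel-Moore homology of $\pi^{-1}(\mathfrak g_{>1})$ has graded character $B_0+(u^n-1)B_{\min}$.

The two Springer fibres have homology of dimension $12$ and $6$, and $w_0$ acts on $H_{2i}$ by $(-1)^i$. Up to sign, the sum in Corollary 1.3 is therefore $12+6((-1)^n-1)$. So $L$ is unitary for $n=0,2$ and not for $n=1$. These are the two regions of complementary series found in [21].

### 1.5. Earlier work

The unitary dual is known for $GL_n$ [27] and $G_2$ [21], and its Iwahori-spherical part is known for $F_4$ [11]. In higher rank the classifications concern special classes of representations, such as spherical ones [4], generic ones [5], and those of good parity for classical groups [3]. They proceed type by type.

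The statement of Theorem 1.2 is modelled on the theory for real groups. There Adams, van Leeuwen, Trapa and Vogan [1] compute signatures from Kazhdan-Lusztig polynomials. Schmid and Vilonen [25] conjectured the analogue of (a), and Davis and Vilonen [13] proved the analogue of (c). Barbasch and Ciubotaru [6] introduced the use of $\bullet$ for Hecke algebras, and conjectured a relation between signatures and Kazhdan-Lusztig polynomials in the style of [1]. We know of no earlier proof of (a), (b) or (c).

For a contracting torus action, Theorem 2.2 below is the known local Hodge-Riemann theorem; see [8, §14] and [28]. Hyperbolic restriction and the hard Lefschetz theorem are used in [14], following Grojnowski, to study Jantzen filtrations. The description of the simple modules in Subsection 3.2 is that of Ginzburg and Lusztig [10, Chapter 8], [17]. The new ingredient is the Hodge-Riemann theorem for an action with weights of both signs.

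The excluded parameters for $G_2$ and $F_4$ have a geometric realization in small characteristic [2], where our argument does not apply.

## 2. Hodge-Riemann relations for a hyperbolic action

### 2.1. Hodge modules

By a Hodge module we mean a polarized pure Hodge module [24]. We use complex coefficients, so we allow direct summands of complexifications, and we suppress Tate twists. The polarization of $K$ is a pairing $K\otimes\overline K\to\mathbb D$ with values in the dualizing complex. For a closed subset $Z$ it gives a sesquilinear product
$$H^j_Z(K)\times H^{j'}_Z(K)\to H^{BM}_{-j-j'}(Z),\qquad(a,b)\mapsto a\cdot b .$$
This product is Hermitian up to a sign which depends only on the parities of the degrees. The same holds equivariantly. On a pure Hodge structure, $J$ denotes the operator which is $i^{r-s}$ in type $(r,s)$.

Let $g:Y\to Y_0$ be projective, $\ell$ a relatively ample class, $K$ a Hodge module on $Y$, and $\Phi$ a fibre of $g$. Taking degrees of zero-cycles gives a pairing $(a,b)$ between $H^n_\Phi(K)$ and $H_\Phi^{-n}(K)$. Let $I^n$ be the quotient of $H^n_\Phi(K)$ by the kernel of this pairing.

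**Theorem 2.1** (Saito [24, Théorème 5.3.1]; see also [12]). *Each $I^n$ is a pure Hodge structure, and $\ell^n:I^{-n}\to I^n$ is bijective for $n\geq0$. There are constants $c_n$, with $c_{n+2}=-c_n$, such that $c_n(Ja,\ell^na)>0$ for every nonzero $a\in I^{-n}$ with $\ell^{n+1}a=0$.*

Indeed, by the decomposition theorem $I^n$ is the summand of ${}^pH^n(g_*K)$ supported at the point $g(\Phi)$. The statement is the relative hard Lefschetz theorem, with its polarization, for these summands.

### 2.2. The theorem

Let $\mathbb T=\mathbf C^\times$ act linearly on $U=U^+\oplus U^0\oplus U^-$, where the summands have positive, zero and negative weights. Write $H_{\mathbb T}=\mathbf C[\hbar]$, so that a line of weight $m$ has Euler class $m\hbar$. Let $K$ be an equivariant Hodge module on a $\mathbb T$-stable open neighbourhood of $0$. Such a neighbourhood contains $U^+$. Put
$$\mathcal M=H^*_{\mathbb T,U^+}(K),\qquad M=\mathcal M/(\hbar-1)\mathcal M .$$

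The equivariant Borel-Moore homology of $U^+$ is free on $[U^+]$, and we put $\int[U^+]=1/\mathrm{eu}(U^+)$. Define a form on $M$ by
$$\langle a,b\rangle=\Big(\int a\cdot b\Big)\Big|_{\hbar=1}.$$
The even and odd parts of $M$ are orthogonal. Let $\overline M$ be the quotient of $M$ by the radical, and let $\overline M_j$ be the image of $\mathcal M^j$. Multiplication by $\hbar$ shows that $\overline M_{j-2}\subset\overline M_j$.

**Theorem 2.2.** *The mixed Hodge structure of $\mathcal M^j$ induces a pure one on $\overline M_j$, and the operators $J$ combine to one operator on $\overline M$. The form is nondegenerate on each $\overline M_j$. There are constants $\epsilon_j$, with $\epsilon_{j+2}=-\epsilon_j$, such that*
$$\epsilon_j\langle Ja,a\rangle>0\qquad\text{for }0\neq a\in\overline M_j\cap\overline M_{j-2}^{\,\perp}.$$

*Proof.* We identify the spaces $\overline M_j$ with the spaces $I^{-n}$ for a suitable quotient of $U\times\mathbf C^N$.

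*Step 1: reductions.* Taking the intermediate extension, we may assume that $K$ is defined on all of $U$.

Let $m$ be a positive common multiple of the nonzero weights. Raise each coordinate of weight $w\neq0$ to the power $m/|w|$. This gives a finite equivariant map $\varphi:U\to U'$, where $\mathbb T/\mu_m$ acts on $U'$ with weights $0,\pm1$, and $\varphi^{-1}(U'^+)=U^+$. Replacing $K$ by $(\varphi_*K)^{\mu_m}$ changes neither $\mathcal M$ nor its pairing, and it rescales $\hbar$ by a positive number. So we may assume that the weights are $0,\pm1$.

The module $\mathcal M$ is finitely generated. Choose $j_0\geq0$ such that $\overline M_j=\overline M_{j-2}$ for $j>j_0$. It suffices to treat $j\le j_0$. Fix $N>j_0$.

*Step 2: the quotient.* Let $\mathbb T$ act on $\mathbf C^N$ with weight $1$. Put $E=U^+\oplus\mathbf C^N$ and
$$Y=\big((E\setminus0)\times U^0\times U^-\big)/\mathbb T .$$
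The map
$$g:Y\to U^0\times(E\otimes U^-),\qquad[z,u_0,u_-]\mapsto(u_0,z\otimes u_-)$$
is projective, because it embeds $Y$ as a closed subvariety of $\mathbf P(E)\times U^0\times(E\otimes U^-)$. The class $\ell=c_1(\mathcal O(1))$ is relatively ample, and $\Phi=g^{-1}(0)=\mathbf P(E)$.

The Hodge module $K'=K\boxtimes\mathbf C[N]$ on $U\times\mathbf C^N$ descends, after a shift by one, to a Hodge module $K_Y$ on $Y$. Restriction to the open set gives maps
$$\kappa:\mathcal M^j=H^{j-N}_{\mathbb T,E}(K')\to H^{j-N+1}_\Phi(K_Y),\qquad\kappa(\hbar a)=\ell\,\kappa(a).$$
Since $K$ is perverse, the costalk of $K'$ at the origin lies in degrees $\ge N$. By the long exact sequence, $\kappa$ is bijective for $j\le N-1$.

*Step 3: the pairings.* Let $a\in\mathcal M^j$ and $b\in\mathcal M^{j'}$, with $j+j'=2N-2$. For reasons of degree,
$$a\cdot b=\langle a,b\rangle\,\hbar^{N-1+\dim U^+}[U^+].$$
Hence $\kappa a\cdot\kappa b=\pm\langle a,b\rangle\,\ell^{\dim E-1}[\mathbf P(E)]$. Taking degrees, we get
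$$(\kappa a,\kappa b)=\pm\langle a,b\rangle,\tag{2.1}$$
where the sign depends only on $N$ and the parity of $j$.

*Step 4: conclusion.* Let $j\le j_0$ and $n=N-1-j\ge0$. By Step 2, $\kappa$ maps $\mathcal M^j$ onto $I^{-n}$. Let $a\in\mathcal M^j$.

Suppose that $a$ maps to zero in $I^{-n}$. By (2.1) it is orthogonal to $\mathcal M^{2N-2-j}$. This space maps onto the whole part of $\overline M$ of the same parity, so $a$ vanishes in $\overline M$.

Conversely, suppose that $\langle a,\mathcal M^j\rangle=0$. By (2.1), $\kappa a$ is orthogonal to $\ell^nI^{-n}=I^n$. So $a$ maps to zero in $I^{-n}$.

Thus $\overline M_j=I^{-n}$, and the form is nondegenerate on it. Under this identification the inclusion $\overline M_{j-2}\subset\overline M_j$ is $\ell$, and the form is $\pm(a,\ell^nb)$. So $\overline M_j\cap\overline M_{j-2}^\perp$ is the kernel of $\ell^{n+1}$, and Theorem 2.1 finishes the proof. □

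## 3. The filtration on a simple module

### 3.1. Springer data

Replace the numbers $k_\alpha$ in (1.1) by nonzero linear forms $\mathbf k_\alpha$ on a real vector space $\mathfrak d$. This gives a graded algebra $\mathbf H$, with $W$ in degree $0$ and $\mathfrak a^*\oplus\mathfrak d^*$ in degree $2$. Its center is $\mathbf C[\mathfrak a\oplus\mathfrak d]^W$.

**Definition 3.1.** A *Springer datum* for $\mathbf H$ consists of the following objects:

- a group $\tilde G=G\times D$, with $G$ connected semisimple and $D$ a torus with real cocharacter space $\mathfrak d$;
- a representation $\mathbb V$ of $\tilde G$, and an equivariant projective map $\pi:\mathbb X\to\mathbb V$;
- an equivariant Hodge module $\mathcal K$ on $\mathbb X$.

They must satisfy four conditions.

(S1) $K=\pi_*\mathcal K$ is perverse, and is supported on finitely many $G$-orbits.

(S2) $\mathbf H\cong\operatorname{Ext}^*_{\tilde G}(K,K)$ as graded algebras. Here $W$ acts by endomorphisms of the Hodge module $K$, and $\mathfrak a^*\oplus\mathfrak d^*$ acts by real combinations of Chern classes of equivariant line bundles on $\mathbb X$.

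(S3) The map from $H_{\tilde G}$ to the center of $\mathbf H$ is the pull-back along a rational linear map $\iota$ from $\mathfrak a\oplus\mathfrak d$ to the real cocharacter space of a maximal torus of $\tilde G$.

(S4) $\delta$ is induced by an automorphism of these objects which is trivial on $D$.

By (S1) and [24, Théorème 5.3.1], the induced pairing on $K$ is a polarization.

**Proposition 3.2.** *If $k$ is geometric, $\mathbb H$ is the specialization at a point $r\in\mathfrak d$ of an algebra $\mathbf H$ with a Springer datum. If $k$ is rational, so is $r$.*

*Proof.* Products of data are data, so let $R$ be irreducible.

In cases (I) and (III) take $\mathbb V=\mathfrak g$, and let $z\in D=\mathbf C^\times$ act by $z^{-2}$. In case (I), $\pi$ is the Springer map and $\mathcal K$ is the shifted constant sheaf. In case (III), $\mathbb X=G\times_P(\overline{\mathcal C}+\mathfrak u)$, where $\mathcal C$ is the nilpotent orbit of a Levi factor of $P$ which carries the cuspidal local system, and $\mathfrak u$ is the nilradical. Then $\mathcal K$ is the corresponding intersection complex.

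Condition (S1) is the generalized Springer correspondence [16]. The isomorphism in (S2) and the description of the center in (S3) are Lusztig's [17, I §6 and II §8]; see also [26]. The action of $W$ is obtained, by intermediate extension and restriction, from an action on a local system with finite monodromy. So it is by morphisms of Hodge modules. For (S4) use a pinned automorphism in case (I). In case (III), $\delta=1$.

In case (II) we may rescale the roots and assume that the type is $B_n$, $n\geq2$. Take $G=Sp_{2n}$ and $\mathbb V=\mathbf C^{2n}\oplus\Lambda^2_0\mathbf C^{2n}$, with $D=(\mathbf C^\times)^2$ scaling the two summands. The nonzero weights of $\mathbb V$ are the roots of $B_n$. Let $\mathbb X$ be the vector bundle over $G/B$ given by the positive weights, with the shifted constant sheaf. Kato [15] proved that $\pi$ is semismall and that its image has finitely many orbits.

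The algebra in (S2) is the convolution algebra of $\mathbb X\times_{\mathbb V}\mathbb X$, computed in $K$-theory in [15]. The computation in homology is the same. By the Bruhat decomposition this algebra is generated by $\mathbf C[\mathfrak a\oplus\mathfrak d]$ and the rank one correspondences, and it acts faithfully on $H_{\tilde G}(\mathbb X)=\mathbf C[\mathfrak a\oplus\mathfrak d]$. The correspondence of a simple root $\beta$ acts by a nonzero multiple of $(\mathbf k_\beta-\beta)\beta^{-1}(1-s_\beta)$. This is the action of $s_\beta-1$ in the faithful polynomial representation of $\mathbf H$. This gives (S2) and (S3), and $\delta=1$. □

Fix a Springer datum from now on.

**Lemma 3.3.** *The adjoint of $h\in\mathbf H$ with respect to the polarization of $K$ is $h^\bullet$.*

*Proof.* Taking adjoints is an anti-linear anti-automorphism $\dagger$ which preserves degrees. It fixes $\mathfrak a^*\oplus\mathfrak d^*$, since cup product with a real class is self-adjoint.

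Let $s=s_\alpha$. By (1.1), both $s$ and $s^\dagger$ solve the equations $\xi t-t\,s(\xi)=\mathbf k_\alpha\xi(\alpha^\vee)$ for $t\in\mathbf C[W]$. Their difference $d$ satisfies $\xi d=d\,s(\xi)$ for all $\xi$. Reducing modulo $\mathfrak d^*$ shows that $d=cs$ for a scalar $c$. Then $c\,\mathbf k_\alpha=0$, so $d=0$. □

### 3.2. Hyperbolic restriction and the simple modules

Let $\sigma$ be a real element of the Lie algebra of a maximal torus of $\tilde G$. Let $\tilde G_0$ be its centralizer, and let $\mathbb T$ be the smallest torus whose Lie algebra contains $\sigma$. Decompose
$$\mathbb V=\mathbb V^+\oplus V\oplus\mathbb V^-$$
according to the sign of the eigenvalues of $\sigma$.

Let $\Sigma$ be the set of real elements of $\operatorname{Lie}\mathbb T$ at which every weight of $\mathfrak g\oplus\mathbb V$ has the same sign as at $\sigma$. It is an open convex cone, so it contains rational points. All the objects of this subsection are the same for every point of $\Sigma$.

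With the maps $V\xleftarrow{\,p\,}V\oplus\mathbb V^+\xrightarrow{\,j\,}\mathbb V$, put $K^+=p_*j^!K$. By Braden's theorem [9], this hyperbolic restriction is pure. Hence, in the $\tilde G_0$-equivariant derived category,
$$K^+\cong\bigoplus_y\mathcal L_y\otimes IC_y .\tag{3.1}$$
Here $y$ runs over pairs consisting of an orbit in $V$ and an irreducible equivariant local system on it. The sheaf $IC_y$ is perverse, and $\mathcal L_y$ is a graded vector space. The group $W$ acts on $\mathcal L_y$ through its action on the perverse cohomology of $K^+$. We have used that the fixed points of $\mathbb T$ in a $G$-orbit form finitely many $\tilde G_0$-orbits.

Let $\varepsilon\in H_{\tilde G_0}$ be the Euler class of $\mathbb V^+\oplus\mathbb V^-$. It has no zero on $\Sigma$, and it acts by zero on every equivariant complex on $\mathbb V\setminus V$. So, if $i:V\to\mathbb V$ is the inclusion, the natural maps
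$$i_*i^!K\to K,\qquad i^!K\to K^+\to i^*K\tag{3.2}$$
become isomorphisms when $\varepsilon$ is inverted.

**Proposition 3.4.** *Let $\sigma'\in\Sigma$. The simple $\mathbf H$-modules on which $H_{\tilde G}$ acts by evaluation at $\sigma'$ are indexed by the $y$ with $\mathcal L_y\neq0$. The module $L_y(\sigma')$ has underlying space $\mathcal L_y$.*

*Proof.* By the Leray-Hirsch theorem, $\operatorname{Ext}_{\tilde G_0}(K,K)=H_{\tilde G_0}\otimes_{H_{\tilde G}}\mathbf H$. With (3.2) this gives
$$\mathbf C_{\sigma'}\otimes_{H_{\tilde G}}\mathbf H\;\cong\;\mathbf C_{\sigma'}\otimes_{H_{\tilde G_0}}\operatorname{Ext}_{\tilde G_0}(K^+,K^+).$$
Choose an isogeny $G'\times\mathbb T\to\tilde G_0$ with $G'$ connected. As $\mathbb T$ acts trivially on $V$, the right hand side is
$$\bigoplus_{y,y'}\operatorname{Hom}(\mathcal L_y,\mathcal L_{y'})\otimes\big(\mathbf C\otimes_{H_{G'}}\operatorname{Ext}^*_{G'}(IC_y,IC_{y'})\big).$$
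This algebra has finite dimension. The Ext groups of positive degree form a nilpotent ideal, and the quotient is $\bigoplus_y\operatorname{End}\mathcal L_y$. □

### 3.3. The filtration and the form

Fix $y$ with $\mathcal L_y\neq0$, and a point $x$ of its orbit. Let $Z_x$ be a maximal reductive subgroup of the stabilizer of $x$ in $\tilde G_0$. It contains $\mathbb T$. The local system corresponds to an irreducible representation $\rho$ of $A=\pi_0(Z_x)$.

Choose a $Z_x$-stable complement $U^0\subset V$ to the tangent space of the orbit, and let $c$ be the dimension of the orbit. Put
$$S^0=x+U^0,\qquad S=S^0+\mathbb V^++\mathbb V^- .$$
In a $Z_x$-stable neighbourhood of $x$, the slice $S$ is transversal to the $\tilde G$-orbits. There $K_S=K|_S[-c]$ is a Hodge module. Put
$$\mathcal M=H^*_{\mathbb T,\,x+\mathbb V^+}(K_S).$$
Up to a shift this is $H^*_{\mathbb T,\,x+\mathbb V^+}(K)$, so it does not depend on the slice. It is a graded module for $\mathbf H$, $H_{\mathbb T}$ and $A$, and these actions commute.

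As in Subsection 2.2, $\int a\cdot b$ is a pairing on $\mathcal M$, now with values in $H_{\mathbb T}[\varepsilon^{-1}]$. It is $A$-invariant, and it is $\bullet$-invariant by Lemma 3.3.

Let $K_S^+=K^+|_{S^0}[-c]$, and let $i_x$ be the inclusion of $x$ in the slice. By base change, $\mathcal M=H^*_{\mathbb T}(i_x^!K_S^+)$. So (3.1) decomposes $\mathcal M$ into free $H_{\mathbb T}$-modules indexed by the pairs $y'$. Let $\mathcal M'$ be the sum of the terms for which the orbit of $y'$ is not that of $x$.

**Lemma 3.5.** *$\mathcal M'$ is an $\mathbf H$-submodule, independent of the choices, and*
$$\mathcal M/\mathcal M'\cong\bigoplus_{\rho'}\rho'\otimes\mathcal L_{x,\rho'}\otimes H_{\mathbb T}.$$
*At every $\sigma'\in\Sigma$ the pairing induces a nondegenerate form on the specialization of $\mathcal M/\mathcal M'$. This specialization is the $\mathbf H$-module $\bigoplus_{\rho'}\rho'\otimes L_{x,\rho'}(\sigma')$.*

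*Proof.* Consider the natural map
$$H^*_{\mathbb T}(i_x^!K_S^+)\to H^*_{\mathbb T}(i_x^*K_S^+).\tag{3.3}$$
The torus acts trivially on $S^0$. So on each summand of (3.1) this map is obtained from the nonequivariant one by tensoring with $H_{\mathbb T}$.

If $y'$ lies on the orbit of $x$, then $IC_{y'}|_{S^0}[-c]$ is a skyscraper near $x$, and the map is the identity. Otherwise its costalk lies in positive degrees and its stalk in negative degrees, and the map is zero. Hence the kernel of (3.3) is $\mathcal M'$, and its image is the stated direct summand. The first description of $\mathcal M'$ does not involve the slice, and the second does not involve the splitting (3.1).

After inverting $\varepsilon$, the maps (3.2) identify (3.3) with $H_{\mathbb T}(i_x^!K_S)\to H_{\mathbb T}(i_x^*K_S)$. These two modules are then free, and the polarization puts them in perfect duality. Our pairing is this duality composed with (3.3). This proves the nondegeneracy.

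Finally, there are no nonequivariant Ext groups of positive degree between skyscrapers. So the nilpotent ideal in the proof of Proposition 3.4 acts by zero on the image of (3.3). This identifies the module structure. □

Put
$$\mathcal E=\operatorname{Hom}_A(\rho,\mathcal M/\mathcal M').$$
This is a free graded $H_{\mathbb T}$-module, and its specialization at $\sigma'\in\Sigma$ is $L_y(\sigma')$. That module is simple and $\mathbf H$ is even, so all degrees in $\mathcal E$ have the same parity. Let $j_1$ be the lowest one.

**Definition 3.6.** $F_pL_y(\sigma')$ is the image of the elements of $\mathcal E$ of degree at most $j_1+2p$.

Clearly $WF_p=F_p$ and $\mathfrak a^*F_p\subset F_{p+1}$. The associated graded module is $\mathcal E/H^{>0}_{\mathbb T}\mathcal E$, which does not depend on $\sigma'$. As a graded $W$-module it is $\mathcal L_y$, up to a shift and a doubling of degrees.

The $A$-isotypic components in Lemma 3.5 are orthogonal. Choosing an invariant inner product on $\rho$, we obtain nondegenerate $\bullet$-invariant forms on the modules $L_y(\sigma')$. They depend continuously on $\sigma'$.

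### 3.4. Proof of the main theorem

Let $L$ have real central character $W\lambda$, and put $\sigma=\iota(\lambda,r)$. By (S3) and Proposition 3.4, $L=L_y(\sigma)$ for a unique $y$. Choose a rational point $\sigma'\in\Sigma$, taking $\sigma'=\sigma$ if the central character is rational. Write $L'=L_y(\sigma')$.

(a) Apply Theorem 2.2 to $K_S$ and to the one-parameter subgroup generated by a positive multiple of $\sigma'$. By Lemma 3.5, the space $\overline M$ of that theorem is $\bigoplus\rho'\otimes L_{x,\rho'}(\sigma')$. On the summand $\rho\otimes L'$ its filtration is that of Definition 3.6.

By (S2), the groups $W$ and $A$ act on $\mathcal M$ by morphisms of mixed Hodge structures, and $\mathfrak a^*$ acts by morphisms of type $(1,1)$. So $J$ commutes with $A$ and $\mathbf H$. By Schur's lemma it is a scalar on $\rho\otimes L'$.

Multiply the form by a suitable constant. Theorem 2.2 then says that it is Hermitian, nondegenerate on each $F_pL'$, and $(-1)^p$-definite on $F_p\cap F_{p-1}^\perp$. This proves (a). The same constant makes the form Hermitian at every point of $\Sigma$.

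(b) The spaces $F_p\cap F_{p-1}^\perp$ give an orthogonal $W$-stable decomposition of $L'$. So (b) holds for $L'$. The forms are nondegenerate on the connected set $\Sigma$, so the signature on each $W$-isotypic component is constant there. The right hand side of (b) is constant too. Hence (b) holds for $L$.

(c) Since $L$ has a nondegenerate $\bullet$-invariant form, it is Hermitian if and only if it is isomorphic to its twist by $\vartheta$. By Schur's lemma this is equivalent to the existence of $\vartheta_L$, which is then unique up to sign. Assume this. Then $L$ is also isomorphic to its twist by $\delta$.

Compose the automorphism in (S4) with an inner automorphism so that it fixes $\sigma$, and hence $\mathbb T$ pointwise. By Proposition 3.4 it fixes $y$. After a further composition with an element of $\tilde G_0$ it fixes $x$.

This automorphism acts on $\mathcal M$ and preserves $\mathcal M'$. It induces a degree-preserving $H_{\mathbb T}$-linear automorphism of $\mathcal E$, which intertwines $h$ with $\delta(h)$. Multiply it by $w_0$. The square of the result is a scalar at each point of $\Sigma$ and has degree zero, so it is a constant. After rescaling we obtain an involution $\vartheta_{\mathcal E}$ which specializes to $\pm\vartheta_L$. In particular $\vartheta_L$ preserves the filtration.

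At each point of $\Sigma$ the adjoint of $\vartheta_{\mathcal E}$ also intertwines $h$ with $\vartheta(h)$. So it equals $\pm\vartheta_{\mathcal E}$, with a sign which is constant on $\Sigma$. At $\sigma'$ the involution preserves the definite subspace $F_0\neq0$ and has real eigenvalues. So the sign is $+$.

It follows that $(a,b)\mapsto\langle a,\vartheta_Lb\rangle$ is a $*$-invariant Hermitian form on $L$. The argument for (b) applies to the group of isometries $W\times\langle\vartheta_{\mathcal E}\rangle$. It shows that the signature of this form is
$$\sum_p(-1)^p\operatorname{tr}(\vartheta_L,\operatorname{gr}_pL).$$
This equals $\pm\dim L$ if and only if $\vartheta_L=\pm(-1)^p$ on $\operatorname{gr}_pL$ for all $p$, with one sign. □

## 4. The graded character

In this section the datum is of kind (I) or (III), and $k\neq0$. After rescaling we may write $\sigma=(\lambda,\frac12)$, where $\lambda$ now denotes a real semisimple element of $\mathfrak g$. Then $V=\mathfrak g_1$ and $\mathbb V^+=\mathfrak g_{>1}$. Let $G_0$ be the centralizer of $\lambda$ in $G$.

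### 4.1. The recursion

Let $e\in\mathfrak g_1$. Complete it to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-1}$. Put
$$\lambda_t=h/2+t(\lambda-h/2)\qquad(0\le t\le1).$$
Let $A$ be the component group of the centralizer of $\lambda$ and the triple. It does not change when $\lambda$ is replaced by $\lambda_t$ with $t>0$.

Let $b^+,b^0,b^-$ be the dimensions of $[\mathfrak g_{>0},e]$, $[\mathfrak g_0,e]$, $[\mathfrak g_{<0},e]$. Their sum is $d=\dim Ge$. Define Laurent polynomials with coefficients in the representation ring of $W\times A$:
$$\chi_y(v)=\sum_jv^j[\mathcal L_y^j],\qquad P_{e,y}(v)=\sum_jv^j[\mathcal H_e^{-j-b^0}(IC_y)],\qquad Q_e(v)=\sum_jv^j[H^{j+d}_{\{e\}}(\mathfrak g,K)].$$

Up to a power of $v$, the first is $\sum_p v^{2p}[\operatorname{gr}_pL_y]$. The second is a Kazhdan-Lusztig polynomial of $\mathfrak g_1$, computed by the algorithm of [20]. The third is a generalized Green function, computed by the algorithm of [19, §24]. Put
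$$X^\pm(\lambda,e)=v^{\,b^+-b^-}\sum_yP_{e,y}(v^{\pm1})\,\chi_y(v).$$

**Theorem 4.1.** *We have*
$$X^+(\lambda,e)=Q_e+\sum_{0<t<1}\big(X^-(\lambda_t,e)-X^+(\lambda_t,e)\big),\tag{4.1}$$
*where only finitely many terms are nonzero. These identities determine all the $\chi_y$, by descending induction on $\dim Ge$.*

*Proof.* Let $\mathcal S=e+\mathfrak g^f$ be the Slodowy slice, and $K_{\mathcal S}=K|_{\mathcal S}[-d]$. Let $N^+$ and $N^0$ be the parts of $\mathfrak g^f$ on which $\operatorname{ad}\lambda$ has eigenvalues $>1$ and $=1$. We claim that
$$X^+(\lambda,e)=\sum_jv^j[H^j_{e+N^+}(K_{\mathcal S})],\qquad X^-(\lambda,e)=\sum_jv^j[H^j_{e+N^0+N^+}(K_{\mathcal S})].\tag{4.2}$$

Let $Z$ be $\{e\}$ or $e+N^0$, and let $G^+$ be the unipotent group with Lie algebra $\mathfrak g_{>0}$. Consider the action map
$$G^+\times(Z+N^+)\to Z+\mathfrak g_{>1}.$$
Over each $z\in Z$ it is an equivariant map between affine spaces, both contracted to a point by a one-parameter subgroup of $\mathbb T$. Its differential at that point is surjective, because $\mathcal S$ is transversal to the orbit of $z$. So the map is a fibration with affine spaces as fibres, of dimension $\dim G^+-b^+$. Since $K$ is $G^+$-equivariant, we get $W\times A$-equivariant isomorphisms
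$$H^j_{Z+N^+}(K_{\mathcal S})\cong H^{j+d-2b^+}_{Z+\mathfrak g_{>1}}(\mathfrak g,K)=H_Z^{j+d-2b^+}(V,K^+).$$

For $Z=\{e\}$, Verdier duality shows that $H^*_Z(V,IC_y)$ has graded character $v^{b^0}P_{e,y}(v)$.

The set $Z=e+N^0$ is a transversal slice in $V$ of codimension $b^0$, and a one-parameter subgroup of $\tilde G_0$ contracts it to $e$. So in this case $H^j_Z(V,IC_y)=\mathcal H_e^{j-2b^0}(IC_y)$, with graded character $v^{b^0}P_{e,y}(v^{-1})$.

As $2b^++b^0-d=b^+-b^-$, the decomposition (3.1) now gives (4.2).

Apply (4.2) to $\lambda_t$, keeping the slice fixed. The eigenvalues of $\lambda_t$ on $\mathfrak g^f$ are affine functions of $t$, and they are $\le0$ at $t=0$. So they can cross the value $1$ only upwards. Hence $N^+=0$ for small $t$, and then $X^+(\lambda_t,e)=Q_e$.

The space $N^+$ stays constant as $t$ increases, except at the finitely many $t$ with $N^0\neq0$. Just after such a $t$ it becomes $N^+\oplus N^0$. By (4.2), the value of $X^+$ then changes from $X^+(\lambda_t,e)$ to $X^-(\lambda_t,e)$. This proves (4.1).

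For $y=(G_0e,\rho)$ we have $P_{e,y}=[\rho]$. These terms cancel on the right hand side of (4.1), and on the left they contribute $v^{b^+-b^-}\sum_\rho[\rho]\chi_{e,\rho}$. Every other $y$ with $P_{e,y}\neq0$ has an orbit which meets $\mathcal S\setminus\{e\}$. That orbit lies in a $G$-orbit of dimension larger than $d$. So (4.1) expresses each $\chi_{e,\rho}$ in terms of characters attached to larger orbits. □

### 4.2. The test for unitarity

Write $\chi_y(w;v)$ for the trace of $w\in W$. By Theorem 1.2(b), the value of $\chi_y$ at $v=\sqrt{-1}$ is the signature character of $L_y$, up to a fourth root of unity. So (4.1) computes signatures from Kazhdan-Lusztig polynomials at $v^2=-1$, in the manner proposed in [6]. Corollary 1.3 takes the following form.

**Corollary 4.2.** *If $w_0=-1$, then $L_y$ is unitary if and only if*
$$|\chi_y(w_0;\sqrt{-1})|=\chi_y(1;1).$$

Only the traces of the two elements $1$ and $w_0$ in (4.1) are needed for this.

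**Remark 4.3.** In types $A_n$ ($n>1$), $D_{2n+1}$ and $E_6$, the criterion of Theorem 1.2(c) involves the diagram automorphism. The isomorphisms in the proof of Theorem 4.1 commute with the automorphisms of $\mathfrak g$ which fix $\lambda$ and the triple. So (4.1) also holds for the traces of such automorphisms. To use it numerically one needs their traces on the stalks of the $IC_y$, which we do not compute here.
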